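\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Var}{\mathrm{Var}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\def\P{{\mathbb P}}

\begin{document}

\title[R\'enyi entropies on tori and lattice decoding]{Sharp comparisons of R\'enyi entropies on flat tori and the capacity of lattice decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the capacity of the Gaussian channel under lattice coding and nearest-lattice-point decoding. At signal-to-noise ratio $A$, it equals $\frac12\log A$ if $A\ge e$ and $A/(2e)$ if $A\le e$. Thus the value $\frac12\log A$ conjectured by Loeliger in 1997 is correct exactly when $A\ge e$. We also find the exact exponent of the success probability at every rate above capacity. Both results follow from a sharp, dimension-free comparison between R\'enyi entropies of a Gaussian vector reduced modulo a lattice, which we prove by coupling two points of the same fiber. The comparison also shows that $e$ is the optimal leading constant in Saloff-Coste's problem of bounding the uniform mixing time of a flat torus by its total variation mixing time.
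\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

A random variable $S$ with density $f$ has \textit{R\'enyi entropy}
$$
h_\alpha(S)=\frac{1}{1-\alpha}\log\int f^\alpha, \qquad \alpha\in(0,1)\cup(1,\infty).
$$
The limiting cases are $h_1(S)=-\int f\log f$ and $h_\infty(S)=-\log\|f\|_\infty$. All logarithms are natural. Let $G$ be a standard Gaussian vector in $\R^n$, and let $\gamma_t$ denote both the law and the density of $\sqrt t\,G$. Then
\begin{equation}\label{eq:gaussian}
h_\alpha(\sqrt t\,G)=\frac n2\log(2\pi c_\alpha t), \qquad c_\alpha=\alpha^{1/(\alpha-1)},
\end{equation}
with $c_1=e$ and $c_\infty=1$. For Gaussians, therefore, the entropy lost by raising the order is recovered by multiplying the variance by a constant that does not depend on $n$.

We study what remains of this principle on a quotient of $\R^n$. Let $L\subset\R^n$ be a lattice, always of full rank, and let $S_t$ be the image of $\sqrt t\,G$ in the torus $\T=\R^n/L$. Its density with respect to Lebesgue measure is
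$$
f_t(x)=\sum_{y\in L}\gamma_t(x+y).
$$
The Shannon entropy of $S_t$ measures how much of the noise $\sqrt t\,G$ can be recovered from its coset, while $h_\infty(S_t)=-\log f_t(0)$ counts the short vectors of $L$. The trade-off between these two quantities is the subject of a problem in coding theory.

A \textit{lattice code} of power $A>0$ is a finite nonempty subset $\mathcal C$ of a translate $L+x_0$ such that
$$
\frac1{|\mathcal C|}\sum_{x\in\mathcal C}|x|^2\le nA.
$$
Its rate is $\frac1n\log|\mathcal C|$. When $x\in\mathcal C$ is sent, the \textit{lattice decoder} receives $x+G$ and returns the nearest point of $L+x_0$. It succeeds with probability $\gamma_1(V)$, where $V=V(L)$ is the Voronoi cell of $L$ at the origin. Let $P_n(R,A)$ be the supremum of this probability over all lattice codes in $\R^n$ of power $A$ and rate at least $R$. Loeliger \cite{Loe97} proved that $P_n(R,A)\to1$ for $R<\frac12\log A$, and he conjectured that this cannot be improved (see also the account in \cite{EZ04}).

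\begin{conj}[Loeliger]\label{conj:main}
For $A>1$, the supremum of the rates $R$ with $P_n(R,A)\to1$ is $\frac12\log A$.
\end{conj}

\begin{rmk}
The choice of decoder matters. Lattice codes attain the Shannon capacity $\frac12\log(1+A)$ if the receiver searches only among the codewords (Urbanke and Rimoldi \cite{UR98}). They also attain it in the dithered scheme of Erez and Zamir \cite{EZ04}, where the received vector is rescaled before it is rounded to the lattice. Conjecture \ref{conj:main} concerns the decoder without rescaling. Poltyrev's converse \cite{Pol94} says that reliable decoding forces $\det L\ge(2\pi e-o(1))^{n/2}$. This would imply the conjecture if the number of lattice points in a ball were close to its volume divided by $\det L$. However, that number can be exponentially larger.
\end{rmk}

\begin{rmk}\label{rmk:SC}
The variable $S_t$ is also the position at time $t$ of Brownian motion on $\T$. Saloff-Coste \cite[Problem 11]{SC10} asked whether its $L^1$ and $L^2$ mixing times are comparable; we follow the formulation in \cite{DR16}. Dadush and Regev \cite{DR16} showed that a comparison up to a polylogarithmic factor in $n$ follows from a reverse Minkowski inequality, which was then proved by Regev and Stephens-Davidowitz \cite{RS24}.
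\end{rmk}

\subsection{Main results}

By \eqref{eq:gaussian}, a Gaussian vector of variance $T/c_\alpha$ has the same entropy of order $\alpha$ for every $\alpha$. Reduction modulo a lattice turns this identity into a monotonicity.

\begin{thm}\label{thm:renyi}
For every lattice $L\subset\R^n$ and every $T>0$, the function
$$
\alpha\longmapsto h_\alpha(S_{T/c_\alpha})
$$
is non-decreasing on $(0,2]$, and its value at $\alpha=2$ is $h_\infty(S_T)$. In particular, for all $t>0$,
\begin{equation}\label{eq:main}
h_\alpha(S_t)\le h_\infty(S_{c_\alpha t})\quad(0<\alpha\le2), \qquad h_1(S_t)\le h_\infty(S_{et}).
\end{equation}
\end{thm}

None of these changes of variance can be reduced (Remark \ref{rmk:sharp}). The next theorem settles Conjecture \ref{conj:main} at every signal-to-noise ratio. Define
$$
C(A)=
\begin{cases}
\frac{A}{2e}, & 0<A\le e,\\[2pt]
\frac12\log A, & A\ge e,
\end{cases}
\qquad\quad b_\alpha=\alpha c_\alpha\quad(0<\alpha<1).
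$$
Note that $b_\alpha\to1$ as $\alpha\to0$, and $b_\alpha\to e$ as $\alpha\to1$.

\begin{thm}\label{thm:capacity}
Let $A>0$. If $0<R<C(A)$, then $P_n(R,A)\to1$. If $R>C(A)$, then
\begin{equation}\label{eq:exponent}
\lim_{n\to\infty}-\frac1n\log P_n(R,A)=E(R,A):=\sup_{0<\alpha<1}(1-\alpha)\left[R-C\left(\frac{eA}{b_\alpha}\right)\right]>0.
\end{equation}
Moreover, $P_n(R,A)\le e^{-nE(R,A)}$ for every $n$.
\end{thm}

\begin{rmk}
Conjecture \ref{conj:main} is thus true for $A\ge e$ and false for $1<A<e$. The failure has a simple cause: the sender can spend all the power on a fraction $A/e$ of the coordinates. The content of the theorem is that no lattice does better. In engineering units, lattice decoding requires an energy per bit of $E_b/N_0=e\log2$, about $2.75$ dB, which is exactly $e$ times the Shannon limit.
\end{rmk}

We turn to the problem in Remark \ref{rmk:SC}. With norms taken with respect to the uniform probability measure on $\T$, put
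$$
d_p(t)=\|(\det L)f_t-1\|_p, \qquad \tau_p=\inf\{t>0: d_p(t)\le1/4\}.
$$
Clearly $\tau_1\le\tau_2\le\tau_\infty$. The relaxation time is given by $1/\trel=2\pi^2\min_{\xi\in L^*\setminus\{0\}}|\xi|^2$, where $L^*$ is the dual lattice.

\begin{thm}\label{thm:mixing}
Every flat torus satisfies
$$
\tau_\infty\le\min\left\{\frac{31}{8}\,\tau_1,\ \ e\,\tau_1+\frac52\sqrt{\tau_1\trel}\right\}.
$$
The constant $e$ is optimal: there are lattices $L_n\subset\R^n$ with $\tau_1\to1$, $\tau_\infty\to e$ and $\trel\to0$.
\end{thm}

\subsection{Comparison with related work}

Our question is motivated by Li's comparison of R\'enyi entropies for weighted Bernoulli sums \cite{Li26}. Li pairs a uniform point of the cube with a point of the largest fiber of the sum, and conditions on their difference modulo two. The conditional law is then a product of two factors, and the Cauchy--Schwarz inequality doubles the order of the entropy. Our argument for the quotient map $\R^n\to\R^n/L$ also conditions on a difference and ends with Cauchy--Schwarz. Three other lines of work are close to ours.

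\begin{enumerate}
\item The inequality $\gamma_t(V)\sum_{y\in L}e^{-|y|^2/2t}\le1$ appears in the work of Chung, Dadush, Liu, and Peikert \cite{CDLP13}, and it is a basic tool in \cite{RS24}. It is the limit $\alpha\to0$ of Theorem \ref{thm:voronoi} below. For lattice decoding it gives only the rate bound $A/2$, which is weaker than Shannon's. For random lattices, a constant-factor gap between smoothing in $L^1$ and in $L^2$ was found by Debris-Alazard, Ducas, Resch, and Tillich \cite{DDRT23}, and our extremal examples are of this kind. For binary linear codes, Samorodnitsky \cite{Sam20} bounded the weight distribution in terms of performance on the erasure channel. Theorem \ref{thm:voronoi} plays a similar role for lattices.

\item Passing from two lattice Gaussians to their sum and difference is the device behind the inequality of Regev and Stephens-Davidowitz \cite{RS17}. At $\alpha=2$, our coupling reduces to a theta function identity of that type. The new observation is that it retains two useful properties for all $\alpha\le2$.

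\item Differentiating in the order and in time simultaneously goes back to Gross \cite{Gro75}; see \cite{BBG12, BGL14} for heat kernel versions. Salez \cite{Sal25} proved a related differential inequality at $\alpha=1$ for all non-negatively curved diffusions. The idea of improving a constant because the gradient of an even function has mean zero is due to Cordero-Erausquin, Fradelizi, and Maurey \cite{CFM04}. Lemma \ref{lem:contraction} is known; see Klartag and Ordentlich \cite{KO24}.
\end{enumerate}

Here is an outline of the proofs.

\begin{enumerate}
\item \textbf{Theorem \ref{thm:renyi}}. Choose a coset of $L$ with density proportional to $f_t^\alpha$, and draw two independent Gaussian points $X,X'$ from it. Given $Z=X-X'$, their midpoint is strongly log-concave, with exactly the constant that it would have in the absence of a lattice. Furthermore, $f_t$ is symmetric about $Z/2$, so $\nabla\log f_t(X)$ has conditional mean zero. These two facts sharpen the Gaussian logarithmic Sobolev inequality for the function $f_t^{\alpha-1}$. The sharpened inequality is the derivative in $\alpha$ of the theorem. Cauchy--Schwarz then takes us from order $2$ to order $\infty$.

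\item \textbf{Theorems \ref{thm:capacity} and \ref{thm:mixing}}. For $\alpha<1$, the entropy $h_\alpha(S_t)$ is easily bounded from below, either by a decoding probability or by the overlap of $S_t$ with the uniform law. Theorem \ref{thm:renyi} converts each bound into an upper bound on $f_T(0)$. Random lattices show that the results are sharp.
\end{enumerate}

\section{Proof of Theorem \ref{thm:renyi}}

Fix $t>0$ and $0<\alpha\le2$. We regard $f=f_t$ as a smooth, positive, even, $L$-periodic function on $\R^n$, and we set $u=\log f$. All derivatives of $u$ are bounded. Put
$$
N=\int_\T f^\alpha=\int_{\R^n}f^{\alpha-1}\gamma_t, \qquad F=\frac{f^{\alpha-1}}{N}.
$$
Let $X$ have density $F\gamma_t$ on $\R^n$, so that $X$ modulo $L$ has density $f^\alpha/N$ on $\T$. Given $X$, choose $X'$ from the fiber $X+L$, giving the point $x'$ probability $\gamma_t(x')/f(X)$. Define
$$
Z=X-X'\in L, \qquad W=\frac{X+X'}{2}=X-\frac Z2.
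$$

\begin{lem}[Fiber coupling]\label{lem:coupling}
For every $z\in L$, the following statements hold.
\begin{enumerate}
\item Given $Z=z$, the vector $W$ has a density proportional to $e^{-U_z}$, where $U_z$ is smooth and $\nabla^2U_z\succeq(\alpha/t)I$.
\item $\E[\nabla u(X)\mid Z=z]=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The joint density of $(W,Z)$ at $(w,z)\in\R^n\times L$ is
$$
\frac1N\,f\left(w+\frac z2\right)^{\alpha-2}\gamma_t\left(w+\frac z2\right)\gamma_t\left(w-\frac z2\right).
$$
Since $|w+z/2|^2+|w-z/2|^2=2|w|^2+|z|^2/2$, we may take
$$
U_z(w)=\frac{|w|^2}{t}+(2-\alpha)\,u\left(w+\frac z2\right).
$$
The function
$$
u(x)+\frac{|x|^2}{2t}=-\frac n2\log(2\pi t)+\log\sum_{y\in L}\exp\left(-\frac{\langle x,y\rangle}{t}-\frac{|y|^2}{2t}\right)
$$
is convex by H\"older's inequality. Hence $\nabla^2u\succeq-I/t$. As $2-\alpha\ge0$, we obtain
$$
\nabla^2U_z\succeq\frac2tI-\frac{2-\alpha}{t}I=\frac\alpha tI.
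$$

(2) Evenness and periodicity give
$$
u\left(\frac z2-w\right)=u\left(w-\frac z2\right)=u\left(\frac z2+w\right).
$$
So $U_z$ is even, and the bounded function $w\mapsto\nabla u(z/2+w)$ is odd. Its integral against $e^{-U_z}$ therefore vanishes.
\end{proof}

The following lemma bounds the maximal correlation across a Gaussian channel. We include its short proof.

\begin{lem}\label{lem:contraction}
Let $Y$ have density proportional to $e^{-U}$ on $\R^n$, where $U$ is smooth and $\nabla^2U\succeq\kappa I$ for some $\kappa>0$. Let $G$ be independent of $Y$, and let $r>0$. If $\varphi:\R^n\to\R$ is bounded and $\E\varphi(Y)=0$, then
$$
\E\left(\E[\varphi(Y)\mid Y+\sqrt r\,G]\right)^2\le\frac{\E\varphi(Y)^2}{1+\kappa r}.
$$
\end{lem}

\begin{proof}
Write $\tilde Y=Y+\sqrt r\,G$ and $g(\tilde Y)=\E[\varphi(Y)\mid\tilde Y]$, with $g$ bounded. Set $\psi(y)=\E g(y+\sqrt r\,G)$. Then $\E\psi(Y)=0$ and
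$$
\sqrt r\,\nabla\psi(y)=\E[g(y+\sqrt r\,G)\,G].
$$
The variables $1,G_1,\dots,G_n$ are orthonormal, so Bessel's inequality gives $r|\nabla\psi(y)|^2\le\Var(g(y+\sqrt r\,G))$. The Brascamp--Lieb inequality \cite{BL76} gives $\kappa\,\E\psi(Y)^2\le\E|\nabla\psi(Y)|^2$. Consequently,
$$
\E g(\tilde Y)^2=\E\psi(Y)^2+\E\,\Var(g(\tilde Y)\mid Y)\ge(1+\kappa r)\,\E\psi(Y)^2.
$$
On the other hand, $\E g(\tilde Y)^2=\E[\varphi(Y)g(\tilde Y)]=\E[\varphi(Y)\psi(Y)]$. By Cauchy--Schwarz,
$$
\left(\E g(\tilde Y)^2\right)^2\le\E\varphi(Y)^2\cdot\E\psi(Y)^2\le\E\varphi(Y)^2\cdot\frac{\E g(\tilde Y)^2}{1+\kappa r},
$$
which is the claim.
\end{proof}

We now compare the two quantities
$$
D=\E\log F(X), \qquad J=\E|\nabla u(X)|^2.
$$
The first is the relative entropy of $X$ with respect to $\gamma_t$.

\begin{lem}\label{lem:lsi}
For $0<\alpha\le2$, we have
\begin{equation}\label{eq:lsi}
D\le\frac t2\,(\alpha\log\alpha-\alpha+1)\,J.
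\end{equation}
\end{lem}

\begin{proof}
Both sides vanish at $\alpha=1$, so assume $\alpha\ne1$. For $0\le s<t$, let $F_s=F*\gamma_{t-s}$. These functions are periodic and bounded away from zero, and their derivatives are bounded uniformly in $s$. From $\partial_s\gamma_s=\frac12\Delta\gamma_s$ and $\partial_sF_s=-\frac12\Delta F_s$, integration by parts gives
$$
\frac{d}{ds}\int_{\R^n}\gamma_s\,F_s\log F_s=\frac12\int_{\R^n}\gamma_s\,\frac{|\nabla F_s|^2}{F_s}.
$$
The integral on the left tends to $D$ as $s\to t$. It tends to $0$ as $s\to0$, because $F_0(0)=\int F\gamma_t=1$. Hence
\begin{equation}\label{eq:interpolation}
D=\frac12\int_0^t\int_{\R^n}\gamma_s\,F_s\,|\nabla\log F_s|^2\,ds.
\end{equation}

Take $G$ independent of $(X,X')$, and for $0<s<t$ set
$$
B_s=\frac st\left(X+\sqrt r\,G\right), \qquad r=\frac{t(t-s)}{s}.
$$
The joint density of $(B_s,X)$ at $(b,x)$ is
$$
F(x)\,\gamma_t(x)\,\gamma_{s(t-s)/t}\left(b-\frac stx\right)=\gamma_s(b)\,\gamma_{t-s}(x-b)\,F(x).
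$$
It follows that $B_s$ has density $\gamma_sF_s$. Since $\nabla F=(\alpha-1)F\nabla u$, it also follows that
$$
\nabla\log F_s(B_s)=(\alpha-1)\,\E[\nabla u(X)\mid B_s].
$$
Thus \eqref{eq:interpolation} becomes
\begin{equation}\label{eq:D}
D=\frac{(\alpha-1)^2}{2}\int_0^t\E\big|\E[\nabla u(X)\mid B_s]\big|^2\,ds.
\end{equation}

By Jensen's inequality, conditioning on $Z$ as well can only increase the integrand. Given $Z=z$, observing $B_s$ is the same as observing $W+\sqrt r\,G$. Lemma \ref{lem:coupling} allows us to apply Lemma \ref{lem:contraction}, with $\kappa=\alpha/t$, to the conditional law of $W$ and to each function $w\mapsto\partial_iu(z/2+w)$. Summing over $i$ and averaging over $z$, we get
\begin{equation}\label{eq:gain}
\E\big|\E[\nabla u(X)\mid B_s]\big|^2\le\E\big|\E[\nabla u(X)\mid B_s,Z]\big|^2\le\frac{s}{s+\alpha(t-s)}\,J.
\end{equation}
Finally,
$$
\int_0^t\frac{s\,ds}{s+\alpha(t-s)}=t\,\frac{\alpha\log\alpha-\alpha+1}{(\alpha-1)^2}.
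$$
Inserting \eqref{eq:gain} into \eqref{eq:D} proves \eqref{eq:lsi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:renyi}]
Let $H(\alpha,t)=h_\alpha(S_t)$. This function is continuous on $(0,\infty)^2$, and for $\alpha\ne1$ it equals $(\log N)/(1-\alpha)$. We have $\partial_\alpha\log N=\E u(X)$ and $D=(\alpha-1)\E u(X)-\log N$. Therefore
$$
\partial_\alpha H=\frac{\E u(X)}{1-\alpha}+\frac{\log N}{(1-\alpha)^2}=-\frac{D}{(\alpha-1)^2}.
$$
The heat equation and integration by parts on $\T$ give
$$
\partial_tH=\frac{\alpha}{2(1-\alpha)N}\int_\T f^{\alpha-1}\Delta f=\frac{\alpha}{2N}\int_\T f^{\alpha}|\nabla u|^2=\frac\alpha2J.
$$
Along the curve $t(\alpha)=T/c_\alpha$, we have
$$
\frac{t'(\alpha)}{t(\alpha)}=-\frac{d}{d\alpha}\,\frac{\log\alpha}{\alpha-1}=\frac{\alpha\log\alpha-\alpha+1}{\alpha(\alpha-1)^2}.
$$
For $\alpha\in(0,1)\cup(1,2]$, these three formulas and Lemma \ref{lem:lsi} yield
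$$
\frac{d}{d\alpha}H(\alpha,t(\alpha))=\frac{1}{(\alpha-1)^2}\left[\frac{t(\alpha)}2(\alpha\log\alpha-\alpha+1)J-D\right]\ge0.
$$
By continuity at $\alpha=1$, the function is non-decreasing on all of $(0,2]$.

It remains to identify the endpoint, where $c_2=2$. The semigroup property, Cauchy--Schwarz and evenness give
$$
f_T(x)=\int_\T f_{T/2}(x-y)f_{T/2}(y)\,dy\le\int_\T f_{T/2}^2=f_T(0).
$$
Hence
\begin{equation}\label{eq:doubling}
h_2(S_{T/2})=-\log f_T(0)=h_\infty(S_T).
\end{equation}
Taking $T=c_\alpha t$ gives \eqref{eq:main}.
\end{proof}

\begin{rmk}
Replacing the fraction in \eqref{eq:gain} by $1$ recovers the usual logarithmic Sobolev inequality, which is too weak for Theorem \ref{thm:renyi}. Lemma \ref{lem:contraction} cannot be applied to $X$ directly, since $X$ need not be log-concave. Conditioning on $Z$ restores log-concavity, and by statement (2) of Lemma \ref{lem:coupling} it leaves $\nabla u(X)$ centered.
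\end{rmk}

\section{Proof of Theorem \ref{thm:capacity}}

The converse rests on an inequality in which the dimension does not appear. Write
$$
\Theta(T)=\sum_{y\in L}e^{-|y|^2/2T}=(2\pi T)^{n/2}f_T(0).
$$

\begin{thm}\label{thm:voronoi}
For every lattice $L$, every $t>0$ and every $0<\alpha<1$,
$$
\gamma_t(V)\le\Theta(b_\alpha t)^{-(1-\alpha)}.
$$
\end{thm}

\begin{proof}
Up to a null set, $V$ is a fundamental domain for $L$. Moreover, $f_{\alpha t}\ge\gamma_{\alpha t}$, and $\gamma_{\alpha t}^\alpha$ is a constant multiple of $\gamma_t$. Hence
$$
\int_\T f_{\alpha t}^\alpha\ge\int_V\gamma_{\alpha t}^\alpha=\gamma_t(V)\int_{\R^n}\gamma_{\alpha t}^\alpha.
$$
By \eqref{eq:gaussian}, this says that
\begin{equation}\label{eq:lower}
h_\alpha(S_{\alpha t})\ge\frac n2\log(2\pi b_\alpha t)+\frac{\log\gamma_t(V)}{1-\alpha}.
\end{equation}
In the other direction, \eqref{eq:main} and \eqref{eq:doubling} give
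$$
h_\alpha(S_{\alpha t})\le h_\infty(S_{b_\alpha t})=\frac n2\log(2\pi b_\alpha t)-\log\Theta(b_\alpha t).
$$
Comparing the two bounds completes the proof.
\end{proof}

\begin{rmk}\label{rmk:sharp}
Fix $L$ and $\beta\in(0,2]\cup\{\infty\}$, and choose $\alpha<\min\{\beta,1\}$. By Theorem \ref{thm:renyi}, \eqref{eq:lower} and $\Theta\ge1$,
$$
\frac{\log\gamma_{T/b_\alpha}(V)}{1-\alpha}\le h_\beta(S_{T/c_\beta})-\frac n2\log(2\pi T)\le0.
$$
The left side tends to $0$ as $T\to0$. Thus every comparison in Theorem \ref{thm:renyi} is asymptotically an equality, and it fails if the variance on its larger side is multiplied by a constant less than one.
\end{rmk}

For the constructions we use Siegel's mean value theorem \cite{Sie45}. For $k\ge2$ and $v>0$, there is a random lattice $\Lambda\subset\R^k$ of determinant $v$ such that
\begin{equation}\label{eq:siegel}
\E\sum_{y\in\Lambda\setminus\{0\}}g(y)=\frac1v\int_{\R^k}g
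\end{equation}
for every non-negative Borel function $g$. The next lemma is the usual averaging argument (compare \cite{Pol94, Loe97}), carried out in a subspace.

\begin{lem}\label{lem:codes}
Fix $0<\theta\le1$ and $a>0$ with $\theta a<A$. There are lattice codes in $\R^n$ of power $A$ and rate at least
$$
\frac\theta2\log\frac{A}{\theta a}-o(1)
$$
whose success probability tends to $1$ if $a>1$, and is at least
$$
\exp\left(-\frac{\theta n}{2}(a-1-\log a)-o(n)\right)
$$
if $a<1$.
\end{lem}

\begin{proof}
Let $k=\lceil\theta n\rceil$, and let $B\subset\R^k$ be the centered ball of radius $\sqrt{ka}$. Take $\Lambda$ as in \eqref{eq:siegel} with $v=k\,\vol(B)$. If $x\in B$ lies outside $V(\Lambda)$, then $x+B$ contains a nonzero point of $\Lambda$. By \eqref{eq:siegel}, this has probability at most $1/k$. So we can fix $\Lambda$ with
$$
\gamma_1(V(\Lambda))\ge(1-1/k)\,\gamma_1(B).
$$
Averaging over translates, we find a translate of $\Lambda$ that has at least
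$$
\frac1k\left(\frac{nA}{ka}\right)^{k/2}
$$
points in the centered ball of radius $\sqrt{nA}$ in $\R^k$. Padded with zeros, these points form a code of power $A$ and of the stated rate in a translate of $L=\Lambda\oplus M\Z^{n-k}$. For large $M$, we have $\gamma_1(V(L))\ge(1-2/k)\gamma_1(B)$. If $a>1$, then $\gamma_1(B)\to1$ by the law of large numbers. If $a<1$, then $\log\gamma_1(B)=-\frac k2(a-1-\log a)+o(k)$ by Cram\'er's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:capacity}]
We begin with the converse. Let $\mathcal C\subset L+x_0$ have power $A$ and rate at least $R$. Fix $0<\alpha<1$, and put $T=\max\{A,b_\alpha\}$. Convolution with a probability measure does not increase the maximum of a density, so $f_T(x_0)\le\|f_{b_\alpha}\|_\infty=f_{b_\alpha}(0)$. Together with Jensen's inequality, this gives
$$
|\mathcal C|\,e^{-nA/2T}\le\sum_{x\in\mathcal C}e^{-|x|^2/2T}\le(2\pi T)^{n/2}f_T(x_0)\le\left(\frac{T}{b_\alpha}\right)^{n/2}\Theta(b_\alpha).
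$$
In both cases $A\le b_\alpha$ and $A\ge b_\alpha$, we have
$$
\frac{A}{2T}+\frac12\log\frac{T}{b_\alpha}=C\left(\frac{eA}{b_\alpha}\right).
$$
Therefore $\log\Theta(b_\alpha)\ge n[R-C(eA/b_\alpha)]$, and Theorem \ref{thm:voronoi} yields
$$
\gamma_1(V)\le\exp\left(-n(1-\alpha)\left[R-C\left(\frac{eA}{b_\alpha}\right)\right]\right).
$$
Optimizing over $\alpha$ proves $P_n(R,A)\le e^{-nE(R,A)}$. Since $C$ is continuous and $b_\alpha\to e$ as $\alpha\to1$, the exponent is positive whenever $R>C(A)$.

Next, let $0<R<C(A)$. For $\theta=\min\{1,A/e\}$, we have $\frac\theta2\log(A/\theta)=C(A)$. Lemma \ref{lem:codes}, with $a>1$ close enough to $1$, shows that $P_n(R,A)\to1$.

It remains to attain the exponent when $R>C(A)$. For $0<\alpha<1$, define
$$
\theta_\alpha=\min\left\{1,\frac{A}{b_\alpha}\right\}, \qquad R_\alpha=\frac{\theta_\alpha}{2}\log\frac{A}{\theta_\alpha\alpha}.
$$
The function $R_\alpha$ is continuous. It tends to $C(A)$ as $\alpha\to1$ and to infinity as $\alpha\to0$. Given $\delta>0$, we can therefore choose $\alpha$ with $R_\alpha=R+\delta$. The definitions give
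$$
C\left(\frac{eA}{b_\alpha}\right)=\frac{\theta_\alpha}{2}\log\frac{eA}{\theta_\alpha b_\alpha},
$$
and hence
$$
(1-\alpha)\left[R_\alpha-C\left(\frac{eA}{b_\alpha}\right)\right]=(1-\alpha)\frac{\theta_\alpha}{2}\log\frac{c_\alpha}{e}=\frac{\theta_\alpha}{2}(\alpha-1-\log\alpha).
$$
The left side is at most $E(R,A)+\delta$. Applying Lemma \ref{lem:codes} with $\theta=\theta_\alpha$ and $a=\alpha$, we conclude that
$$
\limsup_{n\to\infty}-\frac1n\log P_n(R,A)\le E(R,A)+\delta.
$$
Letting $\delta\to0$ proves \eqref{eq:exponent}.
\end{proof}

\section{Proof of Theorem \ref{thm:mixing}}

Write $q_t=(\det L)f_t$. Each $d_p$ is continuous and non-increasing, and Poisson summation gives
$$
q_t(x)=\sum_{\xi\in L^*}e^{-2\pi^2t|\xi|^2}e^{2\pi i\langle\xi,x\rangle}.
$$
In particular, $d_\infty(t)=q_t(0)-1=\sum_{\xi\ne0}e^{-2\pi^2t|\xi|^2}$. Also, every Fourier coefficient of $q_t-1$ is at most $d_1(t)$. Hence
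\begin{equation}\label{eq:gap}
d_\infty(t+s)\le e^{-s/\trel}d_\infty(t), \qquad d_1(t)\ge e^{-t/\trel}.
\end{equation}

\begin{lem}\label{lem:tv}
For all $t>0$ and $0<\alpha<1$,
$$
1+d_\infty(c_\alpha t)\le\left(1-\frac{d_1(t)}{2}\right)^{-1/(1-\alpha)}.
$$
\end{lem}

\begin{proof}
We have $q_t^\alpha\ge\min\{q_t,1\}$, and the mean of the right side over $\T$ is $1-d_1(t)/2$. Thus
$$
h_\alpha(S_t)\ge\log\det L+\frac{1}{1-\alpha}\log\left(1-\frac{d_1(t)}2\right).
$$
Since $h_\infty(S_T)=\log\det L-\log(1+d_\infty(T))$, the lemma follows from \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mixing}]
We have $d_1(\tau_1)\le1/4$, so \eqref{eq:gap} gives $\trel\le\tau_1/\log4$. First apply Lemma \ref{lem:tv} with $\alpha=2/3$, for which $c_\alpha=27/8$. It gives
$$
d_\infty\left(\frac{27}{8}\tau_1\right)\le\left(\frac87\right)^3-1<\frac12.
$$
By \eqref{eq:gap}, we obtain $\tau_\infty\le\frac{27}8\tau_1+\trel\log2\le\frac{31}8\tau_1$.

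Now take $\alpha=1-\eta$ with $0<\eta\le1/2$. The function $c_{1-\eta}=\exp\sum_{j\ge0}\eta^j/(j+1)$ is convex in $\eta$, and $c_{1/2}=4<3e/2$. Therefore $c_{1-\eta}\le e(1+\eta)$. Lemma \ref{lem:tv} and \eqref{eq:gap} give
$$
\tau_\infty\le e(1+\eta)\tau_1+\trel\left(\frac1\eta\log\frac87+\log4\right).
$$
With $\eta=\frac14\sqrt{\trel/\tau_1}<\frac14$, this yields
$$
\tau_\infty\le e\tau_1+\left(\frac e4+4\log\frac87+\sqrt{\log4}\right)\sqrt{\tau_1\trel}\le e\tau_1+\frac52\sqrt{\tau_1\trel}.
$$

To prove optimality, set $\varepsilon=n^{-1/4}$, $t_n=e^{2\varepsilon}$ and $v=(2\pi e)^{n/2}$. Let $g$ be the restriction of the density $\gamma_{t_n}$ to the set $\{|x|^2\ge(1-\varepsilon)nt_n\}$, and put $m=\int g$. Direct substitution and Chebyshev's inequality give
$$
v\sup g=e^{-\varepsilon n/2}, \qquad 1-m\le\frac{2}{\sqrt n}.
$$
For a lattice $L$ of determinant $v$, the function $\tilde q=v\sum_{y\in L}g(\cdot+y)$ has mean $m$ over $\T$ and satisfies $0\le\tilde q\le q_{t_n}$. Its mean square is
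$$
v\sum_{y\in L}\int_{\R^n}g(x)g(x+y)\,dx.
$$
By \eqref{eq:siegel}, the expectation of this quantity for a random lattice is $v\int g^2+m^2$. So there is a lattice $L_n$ with $\|\tilde q-m\|_2^2\le e^{-\varepsilon n/2}$. For this lattice,
\begin{equation}\label{eq:example-1}
d_1(t_n)\le2(1-m)+e^{-\varepsilon n/4}\longrightarrow0.
\end{equation}
Hence $\tau_1\le1+o(1)$, and $\trel\to0$ by \eqref{eq:gap}. On the other hand, for every $T>0$,
\begin{equation}\label{eq:example-infty}
1+d_\infty(T)\ge v\gamma_T(0)=(e/T)^{n/2},
\end{equation}
so $\tau_\infty\ge e-o(1)$. Combined with the upper bound already proved, these estimates force $\tau_1\to1$ and $\tau_\infty\to e$.
\end{proof}

\begin{rmk}[The infinite-dimensional torus]
Let $(\mu_t)$ be a symmetric, non-degenerate Gaussian convolution semigroup on $(\R/\Z)^{\mathbb N}$; see \cite{BS03} for background. \textit{If $\mu_t$ is not singular with respect to Haar measure, then $\mu_T$ has a continuous density for every $T>et$.} Indeed, the total variation distance from $\mu_t$ to Haar measure is $1-\delta$ for some $\delta>0$. After a linear change of variables, each finite-dimensional marginal is the law of some $S_t$ with $d_1(t)/2\le1-\delta$. By Lemma \ref{lem:tv}, the Fourier coefficients of $\mu_{c_\alpha t}$ have sum at most $\delta^{-1/(1-\alpha)}$. Finally, $c_\alpha$ ranges over $(e,\infty)$ as $\alpha$ ranges over $(0,1)$.

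The constant $e$ is optimal here too. Take the product of the tori $\R^n/L_n$ along a subsequence for which the distances in \eqref{eq:example-1} are summable. For $t>1$, the partial products of the densities converge in $L^1$, so $\mu_t$ is absolutely continuous. For $T<e$, inequality \eqref{eq:example-infty} shows that $\mu_T$ has no bounded density.
\end{rmk}

\section{Further directions}

We close with three questions that the present argument does not answer.

\begin{enumerate}
\item \textbf{Curved spaces.} Does $h_1(S_t)\le h_2(S_{et/2})$ hold for Brownian motion started from a point of a compact manifold with non-negative Ricci curvature? Lemma \ref{lem:coupling} depends on the reflections of $\R^n$ in the points of $L/2$, and we know of no substitute for them.

\item \textbf{Packings by translates.} Suppose that $\mathcal C\subset\R^n$ is an arbitrary code of power $A$, and that the sets $x+K$, $x\in\mathcal C$, are disjoint for some $K$ with $\gamma_1(K)\ge1/2$. Is the rate of $\mathcal C$ at most $C(A)+o(1)$? A positive answer would show that the loss against Shannon capacity comes only from using one decoding region for all codewords.

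\item \textbf{Exact mixing thresholds.} Theorem \ref{thm:renyi} shows that relative entropy at most $\delta$ at time $t$ implies $d_\infty(et)\le e^\delta-1$, with no error term. Can the term $\frac52\sqrt{\tau_1\trel}$ in Theorem \ref{thm:mixing} be removed as well?
\end{enumerate}

\end{document}
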